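\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\sg{{\mathfrak S}}
\newcommand\x{{\mathbf x}}
\newcommand\cc{{\mathbf c}}
\newcommand\bG{{\mathbf G}}
\newcommand\bB{{\mathbf B}}
\newcommand\bL{{\mathbf L}}
\newcommand\bP{{\mathbf P}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Equivariant gamma-positivity]{Equivariant gamma-positivity of Coxeter complexes and simplicial arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

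\begin{abstract}
Shareshian and Wachs showed that the Eulerian and binomial-Eulerian symmetric function polynomials are Schur-$\gamma$-positive, and asked for further examples of this equivariant Gal phenomenon. Athanasiadis conjectured that every Weyl group, acting on its Coxeter complex, is an example. We prove this conjecture and express the $\gamma$-coefficients as sums over walks in Kazhdan--Lusztig cells. We then extend the positivity to all finite Coxeter groups, and further to every simplicial hyperplane arrangement with any group of symmetries generated by reflections in its hyperplanes. In particular, Gal's conjecture holds for simplicial arrangements. The corresponding statement for all flag subdivisions of Coxeter complexes is shown to be equivalent to the conjectured $\gamma$-positivity of local $h$-polynomials.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

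In \cite{ShWa}, Shareshian and Wachs study symmetric function analogs $Q_n(\x,t)$ and $\tilde Q_n(\x,t)$ of the Eulerian and binomial-Eulerian polynomials. These record the action of $\sg_n$ on the cohomology of the toric varieties of the permutohedron and the stellohedron. Both are shown in \cite{ShWa} to be Schur-$\gamma$-positive.

More generally, let a finite group $G$ act linearly on a complete simplicial fan $\Sigma$ of dimension $n$, and let $Q_\Sigma(t)$ be the graded character of $G$ on the cohomology ring of $\Sigma$\footnote{The terminology used here is defined in Section~\ref{prelim}.}. The pair $(\Sigma,G)$ exhibits the \emph{equivariant Gal phenomenon} if
\begin{equation}\label{galeq}
Q_\Sigma(t)=\sum_{k=0}^{\lfloor n/2\rfloor}\Gamma_k\,t^k(1+t)^{n-2k},
\end{equation}
where each $\Gamma_k$ is the character of a representation of $G$. For trivial $G$ and flag $\Sigma$, this is predicted by Gal's conjecture \cite{Ga}. Shareshian and Wachs observe that (\ref{galeq}) can fail for flag $\Sigma$ when $G$ is nontrivial, and they ask for more classes for which it holds.

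Their two examples come from the Coxeter complexes of types $A$ and $B$; see Section~\ref{RemSec}. Athanasiadis \cite[Section 5]{At2} conjectured that (\ref{galeq}) holds for every Weyl group acting on its Coxeter complex, and he proved this in type $B$ \cite{At3}. To our knowledge types $D$, $E$ and $F$ have remained open. The numerical statement is known for all finite Coxeter groups by a case-by-case analysis; see \cite[Theorem 1.2]{Ste2}. In another direction, Liao \cite{Li} extended the results of \cite{ShWa} to Chow rings and augmented Chow rings of matroids.

Here we prove the conjecture of Athanasiadis. For every Weyl group we obtain the formula
\begin{equation}\label{introwalk}
\Gamma_k=\sum_{\omega\in\Omega_{2k}}\mu(\omega)\,\Theta_{z_n},
\end{equation}
in which $\Omega_{2k}$ is a set of walks $\omega=(z_0,\dots,z_n)$ in the Kazhdan--Lusztig graph, $\mu(\omega)$ is a nonnegative integer, and $\Theta_z$ is a character (Theorem~\ref{weylth}). The argument treats all types at once, but it relies on Lusztig's classification of unipotent characters. A separate argument, based on the Hodge--Riemann relations, completes the proof for \emph{all} finite Coxeter groups (Theorem~\ref{coxth}).

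Our most general result, Theorem~\ref{arrth}, is that (\ref{galeq}) holds when
\begin{itemize}
\item $\Sigma$ is the fan of any simplicial hyperplane arrangement, and
\item $G$ is any group of symmetries of the arrangement that is generated by reflections in some of its hyperplanes.
\end{itemize}
For trivial $G$ this is Gal's conjecture for simplicial arrangements. It answers a question in \cite{DHMPR}, where restrictions of reflection arrangements are treated. Some hypothesis on $G$ is needed, as we show in Section~\ref{RemSec}.

One would like to allow every invariant flag subdivision of a Coxeter complex. We do not prove this. We show in Corollary~\ref{equivcor} that it is equivalent to the case of geometric triangulations in a conjecture of Athanasiadis on local $h$-polynomials \cite{At1}, which involves no group action.

The paper is organized as follows. In Section~\ref{prelim} we recall some facts about fans and derive a character formula. Formula (\ref{introwalk}) is proved in Section~\ref{WeylSec}, and the noncrystallographic groups are treated in Section~\ref{NoncrSec}. Arrangements and other subdivisions are the subject of Section~\ref{ArrSec}. In Section~\ref{RemSec} we return to the polynomials of \cite{ShWa} and discuss the hypotheses.

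\section{Preliminaries}\label{prelim}

Let $V$ be a Euclidean space of dimension $n$, and let $\Sigma$ be a complete simplicial fan in $V$. The ring $\R[\Sigma]$ of continuous piecewise polynomial functions on $\Sigma$ is the Stanley--Reisner ring of the underlying simplicial sphere. Let
$$A(\Sigma)=\bigoplus_{j=0}^nA^j(\Sigma):=\R[\Sigma]/(V^*)$$
be its quotient by the ideal generated by the linear functions. When $\Sigma$ is rational, $A^j(\Sigma)$ is the degree $2j$ cohomology of the associated toric variety \cite{Da}. If a finite group $G\le O(V)$ preserves $\Sigma$, we put
$$Q_\Sigma(t):=\sum_j[A^j(\Sigma)]\,t^j,$$
where brackets denote the character of a representation. We regard $0$ as a character.

\begin{defn}
A polynomial whose coefficients are virtual characters of $G$ is \emph{$\gamma$-positive of degree $d$} if it equals $\sum_{k\le d/2}\Gamma_kt^k(1+t)^{d-2k}$ for some characters $\Gamma_k$. The pair $(\Sigma,G)$ \emph{exhibits the equivariant Gal phenomenon} if $Q_\Sigma(t)$ is $\gamma$-positive of degree $n$.
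\end{defn}

This property of polynomials is preserved by induction, by restriction, and by sums of polynomials of the same degree. It is also preserved by products, with the degrees adding.

Let $M=\bigoplus_{i=0}^dM^i$ be a finite dimensional graded real vector space with a nondegenerate symmetric bilinear form that pairs $M^i$ with $M^{d-i}$. A self-adjoint operator $L$ of degree one \emph{polarizes $M$ in degree $d$} if, for all $i\le d/2$,
\begin{itemize}
\item $L^{d-2i}:M^i\to M^{d-i}$ is bijective, and
\item $(-1)^i(a,L^{d-2i}a)>0$ for all nonzero $a$ in $P^i:=M^i\cap\ker L^{d-2i+1}$.
\end{itemize}
Suppose that $\Sigma$ admits a strictly convex piecewise linear function. By McMullen's theorem \cite{Mc}, there is an isomorphism $\int:A^n(\Sigma)\to\R$ such that every such function polarizes $A(\Sigma)$ in degree $n$ for the form $(a,b)=\int ab$. If one such function $L$ is $G$-invariant, then $\int$ is $G$-invariant, since $L^n$ spans $A^n(\Sigma)$. The real isotypic components of $A(\Sigma)$ are then mutually orthogonal, and each of them is polarized by $L$.

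Now let $W\le O(V)$ be a finite reflection group, with closed fundamental chamber $C$ and set of simple reflections $S$. We call $W$ \emph{essential} if $|S|=n$. For $J\subseteq S$, let $W_J=\langle J\rangle$, let $V_J$ be the span of the roots of $W_J$, and let $C_J$ be the face of $C$ fixed by $W_J$. Thus $\dim C_J=n-|J|$. Define a polynomial with virtual character coefficients by
$$D_J(t)(w):=\det(t-w|V_J),\qquad w\in W_J.$$
We write $Q_W(t)$ for the polynomial $Q_\Sigma(t)$ of the \emph{Coxeter fan}, which consists of the chambers of $W$ in $V_S$ and their faces.

We say that $\Sigma$ is \emph{compatible} with $W$ if it is $W$-invariant and $C$ is a union of its cones. In this case let
$$h_J(t):=\sum_{\substack{\sigma\in\Sigma\\ \sigma\subseteq C_J}}t^{\dim\sigma}(1-t)^{n-|J|-\dim\sigma},\qquad
\ell_J(t):=\sum_{K\supseteq J}(-1)^{|K\setminus J|}h_K(t).$$
If $W$ is essential, then $C_J$ is the cone over a simplex, and $\ell_J(t)$ is Stanley's local $h$-polynomial \cite{St} of the triangulation that $\Sigma$ induces on this simplex.

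The first formula below is well known; see \cite{Pr,DoLu,Ste1}. The second is an equivariant analog of \cite[Theorem 3.2]{St}.

\begin{prop}\label{charprop}
For every finite reflection group $W$,
\begin{equation}\label{coxchar}
Q_W(t)=\sum_{J\subseteq S}\Ind_{W_J}^WD_J(t).
\end{equation}
If $\Sigma$ is compatible with $W$, then
\begin{equation}\label{subchar}
Q_\Sigma(t)=\sum_{J\subseteq S}\ell_J(t)\,\Ind_{W_J}^WQ_{W_J}(t).
\end{equation}
\end{prop}

\begin{proof}
The group $W$ permutes the monomial basis of $\R[\Sigma]$, and the monomials with support $\sigma$ have generating function $(t/(1-t))^{\dim\sigma}$. Each orbit of cones contains exactly one cone $\sigma\subseteq C$. If $J$ is the largest set with $\sigma\subseteq C_J$, then the stabilizer of $\sigma$ is $W_J$, and it fixes $\sigma$ pointwise. By inclusion-exclusion, the graded character of $\R[\Sigma]$ is
$$\sum_J\Ind_{W_J}^W1\sum_{K\supseteq J}\frac{(-1)^{|K\setminus J|}h_K(t)}{(1-t)^{n-|K|}}
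=\sum_K\frac{(-1)^{|K|}h_K(t)}{(1-t)^{n-|K|}}\Ind_{W_K}^W\sgn.$$
Here we used Solomon's identity $\sum_{J\subseteq K}(-1)^{|J|}\Ind_{W_J}^{W_K}1=\sgn$ from \cite{So}.

Since $\R[\Sigma]$ is Cohen--Macaulay, it is free over the symmetric algebra of $V^*$. So $Q_\Sigma(t)$ is obtained by multiplying the series above by the class function $w\mapsto\det(1-tw|V)$. For $w\in W_K$,
$$(-1)^{|K|}\sgn(w)\det(1-tw|V)=(1-t)^{n-|K|}\det(t-w|V_K).$$
Hence
$$Q_\Sigma(t)=\sum_Kh_K(t)\Ind_{W_K}^WD_K(t).$$
For the Coxeter fan every $h_K(t)$ equals $1$, which gives (\ref{coxchar}). To get (\ref{subchar}), substitute $h_K=\sum_{J\supseteq K}\ell_J$ and apply (\ref{coxchar}) to each $W_J$.
\end{proof}

\section{Equivariant $\gamma$-positivity for Weyl groups}\label{WeylSec}

In this section $W$ is an essential Weyl group, $S=\{s_1,\dots,s_n\}$ in any order, and $|w|$ is the length of $w$. We express the multiplicities in $Q_W(t)$ as traces on the Hecke algebra, and then evaluate these traces one cell at a time. We begin by stating the results that we need.

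Let $\mathcal H$ be the Hecke algebra over $\Z[v,v^{-1}]$, with standard basis $T_w$ and relations $(T_s+1)(T_s-v^2)=0$. For $E\in\Irr W$, let $\chi_E$ be the irreducible character of $\Q(v)\otimes\mathcal H$ that becomes $E$ at $v=1$. Let $b_w=v^{-|w|}\sum_{y\le w}P_{y,w}(v^2)T_y$ be the Kazhdan--Lusztig basis, so that $b_s=v^{-1}(1+T_s)$. By \cite{KL1,KL2},
\begin{equation}\label{klrule}
b_sb_y=\begin{cases}(v+v^{-1})\,b_y&\text{if }sy<y,\\[2pt]
\sum_{z:\,sz<z}\mu(z,y)\,b_z&\text{if }sy>y,\end{cases}
\end{equation}
where the symmetric edge weight $\mu(z,y)$ is a nonnegative integer that vanishes unless $|z|-|y|$ is odd.

Write $b_xb_y=\sum_zh_{x,y,z}b_z$, and let $a(z)$ be the largest degree in $v$ of any $h_{x,y,z}$. Let
$$\mathcal D:=\{d\in W:a(d)=|d|-2\deg P_{1,d}\}$$
be the set of distinguished involutions. The following facts are due to Lusztig; see \cite[Chapters 13--15, 18, 20]{Lu2}. We omit the twist by the sign automorphism that is used there.
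\begin{itemize}
\item[(H1)] The function $a$ is constant on each two-sided cell $\cc$. There is a $\Q$-algebra $\mathcal J_\cc$ with basis $\{e_z:z\in\cc\}$ in which the coefficient of $e_z$ in $e_xe_y$ is the coefficient of $v^{a(z)}$ in $h_{x,y,z}$. Its identity element is $\sum_{d\in\mathcal D\cap\cc}e_d$.
\item[(H2)] The formula
$$\phi_\cc(b_x):=\sum_{d\in\mathcal D\cap\cc}\ \sum_{z\in\cc}h_{x,d,z}\,e_z$$
defines a homomorphism $\mathcal H\to\mathcal J_\cc[v,v^{-1}]$. Each $\chi_E$ is the pullback, for a unique $\cc$, of a rational valued irreducible character of $\mathcal J_\cc$. We then say that $E$ \emph{belongs to} $\cc$.
\end{itemize}

Let $\bG$ be a split simply connected semisimple group over $\mathbb F_q$ with Weyl group $W$, Frobenius map $F$ and $F$-stable Borel subgroup $\bB$. As a module over $\bG^F$ and the Hecke algebra at $v=\sqrt q$,
\begin{equation}\label{bimod}
\C[\bG^F/\bB^F]=\bigoplus_{E\in\Irr W}\rho_E\otimes E_{\sqrt q},
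\end{equation}
where the $\rho_E$ are the principal series unipotent representations and $E_{\sqrt q}$ affords $\chi_E$. For $u\in W$, let $R_u$ be the Deligne--Lusztig character induced from the trivial character of a torus of type $u$. Put
$$R_E:=\frac1{|W|}\sum_{u\in W}E(u)R_u,\qquad f(E,E'):=\langle\rho_E,R_{E'}\rangle.$$
Let $\overline X_z$ be the closure of the Deligne--Lusztig variety of $z\in W$. These objects do not depend on the isogeny type of $\bG$. We use three facts about them.
\begin{itemize}
\item[(L1)] The rational numbers $f(E,E')$ are independent of $q$, satisfy $f(E,E')=f(E',E)$, and vanish unless $E$ and $E'$ belong to the same cell. They form the principal series part of Lusztig's Fourier matrix \cite[Theorems 4.23 and 5.25, Proposition 12.6]{Lu1}.
\item[(L2)] For $z\in W$, the intersection cohomology of $\overline X_z$ satisfies
$$\sum_i(-1)^i[I\!H^i(\overline X_z)]\,v^i=v^{|z|}\sum_{E'}\chi_{E'}(b_z)R_{E'}$$
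by \cite[Theorem 3.8]{Lu1}.
\item[(L3)] If $g\in\bG^F$ is a regular element of a torus of type $u$, then $\rho_E(g)=\langle\rho_E,R_u\rangle$ by \cite[7.9]{DeLu}.
\end{itemize}

We also use Steinberg's cross-section theorem, in the following form.
\begin{itemize}
\item[(S)] In a simply connected semisimple group, let $\bU$ be the unipotent radical of a Borel subgroup, and let $\dot c$ represent a product of all the simple reflections, each taken once. Then each regular conjugacy class meets $\bU\dot c\,\bU$ in a single $\bU$-conjugacy class, on which $\bU$ acts freely. See \cite[Theorem 1.4 and 8.9]{Stb} and \cite[Theorem 3.6]{HeLu}.
\end{itemize}

\begin{lem}\label{countlem}
Let $c$ be a product of the elements of $J\subseteq S$ in some order, and let $g\in\bG^F$ be a regular element of a torus $\bT_g$ of type $u$. The number of $F$-stable Borel subgroups $\bB'$ such that $(\bB',g\bB'g^{-1})$ has relative position $c$ is $\big(\Ind_{W_J}^WD_J(q)\big)(u)$.
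\end{lem}

\begin{proof}
Since $\bG$ is simply connected, $\bT_g$ is the full centralizer of $g$. If $\bB'$ is counted, then $\bB'$ and $g\bB'g^{-1}$ lie in the same parabolic subgroup $\bP$ of type $J$. So $g\in\bP$, and hence $\bT_g\subseteq\bP$. The parabolic subgroups of type $J$ containing $\bT_g$ are indexed by the cosets $xW_J$, and the $F$-stable ones are those with $x^{-1}ux\in W_J$. It suffices to show that each of these contains $\det(q-x^{-1}ux|V_J)$ of the subgroups $\bB'$.

Fix such a $\bP$, and let $\bL$ be its Levi subgroup containing $\bT_g$. Then $\bL$ is split, its derived group $\bL'$ is simply connected, and the count can be made in the flag variety of $\bL$. Let $\bB_\bL=\bT\bU$ be an $F$-stable Borel subgroup of $\bL$ with $\bT$ split, and let $\dot c\in\bL'^F$ represent $c$. Let $\mathcal O$ be the $\bL$-class of $g$. As $\bT_g$ is connected, $\mathcal O^F$ is a single $\bL^F$-class. The number we seek is therefore
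\begin{equation}\label{counteq}
|\bT_g^F|\cdot|(\mathcal O\cap\bB_\bL\dot c\,\bB_\bL)^F|\,/\,|\bB_\bL^F|.
\end{equation}

The double coset is the disjoint union of the sets $\bU\dot cy\bU$ for $y\in\bT$. Such a set can meet $\mathcal O$ only if $y\in g\bL'$. The intersection $\bT\cap g\bL'$ is an $F$-stable coset of the split torus $\bT\cap\bL'$, so it has $(q-1)^{|J|}$ rational points. For each such point $y$, multiply $g$ and $\dot cy$ by one central element of $\bL$ to move both into $\bL'$. Then (S) shows that $\mathcal O\cap\bU\dot cy\bU$ is a single free $\bU$-orbit. By Lang's theorem it has $|\bU^F|$ rational points.

Since $|\bT_g^F|=\det(q-u|V)$ and $|\bB_\bL^F|=(q-1)^n|\bU^F|$, the number (\ref{counteq}) equals
$$\det(q-u|V)\,(q-1)^{|J|-n}=\det(q-x^{-1}ux|V_J).\qedhere$$
\end{proof}

For $E\in\Irr W$, define a trace on $\mathcal H$ by
$$\tau_E:=\sum_{E'}f(E,E')\,\chi_{E'}.$$
Formulas like the next one, for the intersection cohomology of Lusztig varieties, go back to Lusztig. See Abreu and Nigro \cite{AbNi} for type $A$ and Trinh \cite{Tr} for general type. We give a direct proof of the case that we need.

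\begin{prop}\label{traceprop}
For all $E\in\Irr W$,
$$\langle Q_W(v^2),E\rangle=v^n\,\tau_E(b_{s_n}\cdots b_{s_1}).$$
\end{prop}

\begin{proof}
We have $v^nb_{s_n}\cdots b_{s_1}=\sum_{J\subseteq S}T_{c_J}$, where $c_J$ is the subproduct of $s_n\cdots s_1$ indexed by $J$. Let $u\in W$. For large $q$, a torus of type $u$ contains a regular element $g\in\bG^F$. The trace of $g\otimes T_{c_J}$ on (\ref{bimod}) is the number in Lemma~\ref{countlem}. (Depending on conventions it is the number for $c_J^{-1}$, which is the same.) Summing over $J$ and using (\ref{coxchar}), we obtain
$$Q_W(q)(u)=\sum_{E'}\rho_{E'}(g)\,\chi_{E'}(v^nb_{s_n}\cdots b_{s_1})\big|_{v=\sqrt q}.$$
By (L3) and the symmetry in (L1),
$$\rho_{E'}(g)=\langle\rho_{E'},R_u\rangle=\sum_Ef(E',E)E(u)=\sum_Ef(E,E')E(u).$$
So the asserted identity holds at $v=\sqrt q$ for all large $q$. Both sides are Laurent polynomials in $v$ that do not depend on $q$, so they are equal.
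\end{proof}

For $z$ in a two-sided cell $\cc$, define a character of $W$ by
\begin{equation}\label{thetadef}
\Theta_z:=\sum_{E\text{ belongs to }\cc}\big\langle I\!H^{|z|+a(z)}(\overline X_z),\rho_E\big\rangle\,E.
\end{equation}
A \emph{walk} is a sequence $\omega=(z_0,\dots,z_n)$ of elements of one two-sided cell such that
\begin{itemize}
\item $z_0\in\mathcal D$,
\item $s_iz_i<z_i$ for $1\le i\le n$, and
\item $z_i=z_{i-1}$ whenever $s_iz_{i-1}<z_{i-1}$.
\end{itemize}
A \emph{move} of $\omega$ is an index $i$ with $z_i\ne z_{i-1}$. Let $\mu(\omega)$ be the product of the numbers $\mu(z_i,z_{i-1})$ over all moves $i$, and let $\Omega_j$ be the set of walks with exactly $j$ moves.

\begin{thm}\label{weylth}
Let $W$ be a Weyl group of rank $n$, and let
$$\Gamma_k:=\sum_{\omega\in\Omega_{2k}}\mu(\omega)\,\Theta_{z_n}.$$
Then
$$Q_W(t)=\sum_{k=0}^{\lfloor n/2\rfloor}\Gamma_k\,t^k(1+t)^{n-2k}.$$
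Consequently the Coxeter fan of $W$ exhibits the equivariant Gal phenomenon.
\end{thm}

\begin{proof}
Fix $E\in\Irr W$. Let $\cc$ be the cell to which it belongs, and let $a$ be the value of the $a$-function on $\cc$. By (L1) and (H2), there is a linear map $\psi:\mathcal J_\cc\to\Q$, independent of $v$, with $\tau_E=\psi\circ\phi_\cc$.

We first determine $\psi$; its signs are those found by Lusztig in \cite[Chapter 6]{Lu1}. For $z\in\cc$, it follows from (H1) that the coefficient of $v^a$ in $\phi_\cc(b_z)$ is $\sum_{d\in\mathcal D\cap\cc}e_ze_d=e_z$. So the coefficient of $v^a$ in $\tau_E(b_z)$ is $\psi(e_z)$. Pairing (L2) with $\rho_E$ and comparing coefficients of $v^{|z|+a}$ gives
\begin{equation}\label{psieq}
\psi(e_z)=(-1)^{|z|+a}\langle\Theta_z,E\rangle.
\end{equation}

By linearity, for every $h\in\mathcal H$ the coefficient of $e_z$ in $\phi_\cc(h)$ is the coefficient of $b_z$ in $\sum_{d\in\mathcal D\cap\cc}hb_d$. Take $h=b_{s_n}\cdots b_{s_1}$ and expand $hb_d$ by applying (\ref{klrule}) $n$ times. Each nonzero term comes from a sequence $d=z_0,z_1,\dots,z_n$ that is weakly decreasing in the left preorder. If $z_n\in\cc$, then the whole sequence lies in $\cc$ and is a walk $\omega$. A walk with $j$ moves contributes $\mu(\omega)(v+v^{-1})^{n-j}e_{z_n}$.

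If $\mu(\omega)\neq0$, then each move changes the parity of the length. Also $|z_0|\equiv a\pmod 2$ by the definition of $\mathcal D$. Thus $|z_n|+a\equiv j\pmod 2$. From Proposition~\ref{traceprop} and (\ref{psieq}) we conclude that
$$\langle Q_W(v^2),E\rangle=\sum_{j=0}^n(-v)^j(1+v^2)^{n-j}\sum_{\omega\in\Omega_j}\mu(\omega)\langle\Theta_{z_n},E\rangle.$$
Walks in cells other than $\cc$ may be included here, since they contribute $0$ by (\ref{thetadef}). The left side is even in $v$, so it equals the sum of the terms with $j$ even. Setting $t=v^2$ completes the proof.
\end{proof}

For example, let $W$ have type $B_2$, and let $\epsilon_i$ be the linear character with value $1$ on $s_i$ and $-1$ on the other generator. The walks of nonzero weight with two moves are $(s_2,s_1s_2,s_2)$ and $(s_2,s_1s_2,s_2s_1s_2)$. One finds $\Theta_{s_2}=[V]+\epsilon_2$ and $\Theta_{s_2s_1s_2}=\epsilon_1$. Hence
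$$Q_W(t)=(1+t)^2+([V]+\epsilon_1+\epsilon_2)\,t,$$
which refines the $h$-polynomial $1+6t+t^2$ of the octagon.

\section{The noncrystallographic groups}\label{NoncrSec}

In this section $W$ is any essential finite reflection group, $\Sigma$ is its Coxeter fan, and $A=A(\Sigma)$. Recall that all representations of $W$ are defined over $\R$.

Let $\pi(x)$ be the unique point of $C$ in the orbit of $x\in V$. Choose an orthonormal basis $\lambda_1,\dots,\lambda_n$ of $V$ with $\lambda_1$ in the interior of $C$, and put $u_i(x):=\lambda_i\cdot\pi(x)$. These functions are $W$-invariant and piecewise linear on $\Sigma$. The function $L:=u_1$ equals $\max_{w\in W}w\lambda_1\cdot x$, so it is strictly convex. In particular $Q_W(t)$ is palindromic, and (\ref{galeq}) holds for unique \emph{virtual} characters $\Gamma_k$. Since $\sum_iu_i(x)^2=|x|^2$ is a polynomial without constant term, we have
\begin{equation}\label{sos}
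u_2^2+\dots+u_n^2=-L^2\qquad\text{in }A.
\end{equation}

\begin{prop}\label{topprop}
If $n=2m$, then $\Gamma_m$ is a character.
\end{prop}

\begin{proof}
Let $M$ be the isotypic component of $A$ for $E\in\Irr W$. It is polarized by $L$ and preserved by each $u_i$. Let $g_i=\dim P^i$. Setting $t=-1$ in (\ref{galeq}) gives
\begin{equation}\label{topeq}
\dim E\cdot\langle\Gamma_m,E\rangle=(-1)^m\sum_i(-1)^i\dim M^i=g_m-g_{m-1}+g_{m-2}-\cdots.
\end{equation}
The Lefschetz decomposition $M^j=\bigoplus_{i\le j}L^{j-i}P^i$, for $j\le m$, shows two things. First, the form $(-1)^m(a,b)$ on $M^m$ has exactly $g_m+g_{m-2}+\cdots$ positive squares. Second, the form $(-1)^{m-1}(a,L^2b)$ is positive definite on a subspace $N\subseteq M^{m-1}$ of dimension $g_{m-1}+g_{m-3}+\cdots$.

Let $Z$ be a nonzero Euclidean space carrying symmetric operators $\varepsilon_2,\dots,\varepsilon_n$ that square to $1$ and pairwise anticommute. For instance, $Z$ can be the regular representation of a Clifford algebra. The operator $\partial:=\sum_{i=2}^nu_i\otimes\varepsilon_i$ on $M\otimes Z$ is self-adjoint for the product form, and $\partial^2=-L^2\otimes1$ by (\ref{sos}). So for nonzero $a\in N\otimes Z$,
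$$(-1)^m(\partial a,\partial a)=(-1)^{m-1}(a,(L^2\otimes1)a)>0.$$
Thus $\partial$ embeds $N\otimes Z$ as a subspace of $M^m\otimes Z$ on which $(-1)^m(\cdot,\cdot)$ is positive definite. Comparing dimensions and dividing by $\dim Z$, we see that (\ref{topeq}) is nonnegative.
\end{proof}

\begin{thm}\label{coxth}
For every finite Coxeter group $W$, the polynomial $Q_W(t)$ is $\gamma$-positive of degree $|S|$.
\end{thm}

\begin{proof}
By (\ref{coxchar}), $Q_W(t)$ is multiplicative over direct products. By Theorem~\ref{weylth} we may therefore assume that $W$ is dihedral or of type $H_3$ or $H_4$. In particular $n\le4$.

We have $\Gamma_0=1$ and $\Gamma_1=[A^1]-n\cdot1$. Now $A^1$ is the quotient by $V^*$ of the permutation representation on the rays of $\Sigma$. There are $n$ orbits of rays, and $V^*$ has no nonzero invariants. So $A^1$ contains the trivial representation $n$ times, and $\Gamma_1$ is a character. The only remaining coefficient is $\Gamma_2$ for $n=4$, which is a character by Proposition~\ref{topprop}.
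\end{proof}

\section{Simplicial arrangements and flag subdivisions}\label{ArrSec}

In this section $W$ need not be essential. Combining Theorem~\ref{coxth} with (\ref{subchar}) gives a criterion in which no characters appear.

\begin{cor}\label{critcor}
Let $\Sigma$ be compatible with $W$. If $\ell_J(t)$ is $\gamma$-positive of degree $n-|J|$ for every $J\subseteq S$, then $(\Sigma,W)$ exhibits the equivariant Gal phenomenon.
\end{cor}

A finite set $\mathcal A$ of linear hyperplanes in $V$ is a \emph{simplicial arrangement} if all of its closed chambers are simplicial cones. These chambers and their faces form a complete simplicial fan $\Sigma_{\mathcal A}$. We verify the criterion for such fans by means of the next lemma. The use of Lefschetz modules with quadratic relations to prove $\gamma$-positivity is due to Coron, Ferroni and Li \cite{CFL} (see also \cite{Con}), and the lemma is a simple instance of their method.

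\begin{lem}\label{sqlem}
Let $x_1,\dots,x_r$ be commuting self-adjoint operators of degree one on $M$, with $x_i^2=0$ for all $i$. Suppose that $\sum_ic_ix_i$ polarizes $M$ in degree $d$ whenever all $c_i>0$. Then $\sum_j\dim M^j\,t^j$ is $\gamma$-positive of degree $d$.
\end{lem}

\begin{proof}
We use induction on $r$. If $r=0$, then the zero operator polarizes $M$, so $M$ is concentrated in degree $d/2$ and the result holds.

Let $r>0$ and $x=x_r$. The hypothesis says that $M$ is a Lefschetz module, in the sense of Amini, Huh and Larson \cite{AHL}, over $\R[x_1,\dots,x_r]/(x_1^2,\dots,x_r^2)$ with its positive cone. The element $x$ lies in the closure of this cone. By \cite[Corollary 1.11]{AHL}, applied to the subalgebra generated by $x$, the modules
$$M_0:=\ker x/xM\qquad\text{and}\qquad M_1:=M/\ker x,$$
with the forms $(a,b)$ and $(a,xb)$, are Lefschetz modules for the same cone, of degrees $d$ and $d-1$ respectively. (As $x^2=0$, these are the two modules of $x$-primitive elements in that corollary.) The operator $x$ is zero on both, so the induction hypothesis applies to them. Finally,
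$$\dim M^j=\dim M_0^j+\dim M_1^j+\dim M_1^{j-1},$$
so the Hilbert series of $M$ is that of $M_0$ plus $1+t$ times that of $M_1$.
\end{proof}

\begin{thm}\label{arrth}
Let $\mathcal A$ be a simplicial arrangement. Let $W$ be a group that preserves $\mathcal A$ and is generated by reflections in some of the hyperplanes of $\mathcal A$. Then $(\Sigma_{\mathcal A},W)$ exhibits the equivariant Gal phenomenon. Consequently the $h$-polynomial of every simplicial arrangement is $\gamma$-positive.
\end{thm}

\begin{proof}
The group $W$ is finite, since it permutes the unit normals of $\mathcal A$ and these span $V$. Every reflection of $W$ is conjugate to one of the given generators, so its hyperplane is in $\mathcal A$. Hence $\Sigma_{\mathcal A}$ is compatible with $W$, and we check the criterion of Corollary~\ref{critcor}.

Fix $J\subseteq S$, and let $d=n-|J|$ and $b=|S\setminus J|$. Choose linear coordinates $y_1,\dots,y_d$ on the span of $C_J$ in which $C_J=\{y_1\ge0,\dots,y_b\ge0\}$. Let $W'=(\Z/2)^b$ act by changing the signs of $y_1,\dots,y_b$. The $W'$-translates of the cones of $\Sigma_{\mathcal A}$ in $C_J$ form a complete simplicial fan $\Sigma'$ in $\R^d$ that is compatible with $W'$.

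Apply (\ref{subchar}) to $(\Sigma',W')$. For a standard parabolic subgroup $W'_I$, we have $Q_{W'_I}(t)=(1+t)^{|I|}$ with trivial action. So the sign character occurs only in the term $I=\emptyset$, whose coefficient is our $\ell_J(t)$. Thus
\begin{equation}\label{signeq}
\ell_J(t)=\sum_j\dim M^j\,t^j,
\end{equation}
where $M$ is the sign-isotypic component of $A(\Sigma')$.

For $j\le b$, the function $|y_j|$ annihilates $M$. Indeed, every element of $M$ is represented by some $p\in\R[\Sigma']$ that is odd in $y_j$. Since $p$ vanishes where $y_j=0$, the function $p':=\operatorname{sign}(y_j)\,p$ is continuous and lies in $\R[\Sigma']$. Then $|y_j|\,p=y_jp'$ is zero in $A(\Sigma')$.

Let $\beta_1,\dots,\beta_r$ be linear forms on $\R^d$ that define the hyperplanes of $\mathcal A$ not containing $C_J$. Put
$$\bar\beta_i(y):=\beta_i(|y_1|,\dots,|y_b|,y_{b+1},\dots,y_d),\qquad x_i:=|\bar\beta_i|.$$
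These functions are $W'$-invariant and piecewise linear on $\Sigma'$. Each $\bar\beta_i$ is a linear combination of functions that annihilate $M$. Hence $x_i^2=\bar\beta_i^{\,2}$ annihilates $M$.

Let $c_1,\dots,c_r>0$. We claim that
$$L:=\sum_ic_ix_i+\kappa\sum_{j\le b}|y_j|$$
is strictly convex on $\Sigma'$ for large $\kappa$. This can be checked across each wall. If the wall lies in a hyperplane $y_j=0$ with $j\le b$, then the second sum dominates. Any other wall separates two cones in a single translate of $C_J$. On that translate all summands are convex, and at least one $x_i$ bends along the wall. This proves the claim.

It follows that $L$ polarizes $M$ in degree $d$. On $M$ it acts as $\sum_ic_ix_i$. By Lemma~\ref{sqlem} and (\ref{signeq}), $\ell_J(t)$ is $\gamma$-positive of degree $d$, as required. The consequence is the case in which $W$ is trivial.
\end{proof}

We now turn to arbitrary flag fans, that is, fans in which any set of pairwise adjacent rays spans a cone. Statement (1) below is the case of geometric triangulations in \cite[Conjecture 5.4]{At1}.

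\begin{cor}\label{equivcor}
The following statements are equivalent.
\begin{enumerate}
\item The local $h$-polynomial of every flag geometric triangulation of a simplex with $d$ vertices is $\gamma$-positive of degree $d$, for all $d$.
\item Whenever $W$ is an essential finite reflection group and $\Sigma$ is a flag fan compatible with $W$, the pair $(\Sigma,W)$ exhibits the equivariant Gal phenomenon.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (1). Since $C_J$ is convex, the cones of $\Sigma$ in $C_J$ form an induced subcomplex, which is therefore flag. So (2) follows from Corollary~\ref{critcor}.

Assume (2). Realize a given flag triangulation as a fan that subdivides the positive orthant of $\R^d$. Reflect it in the coordinate hyperplanes to obtain a complete fan $\Sigma'$. Two adjacent rays of $\Sigma'$ cannot have opposite signs in any coordinate. So pairwise adjacent rays lie in a common orthant, and $\Sigma'$ is flag. As in (\ref{signeq}), the given local $h$-polynomial is the multiplicity of the sign character of $(\Z/2)^d$ in $Q_{\Sigma'}(t)$. It is therefore $\gamma$-positive.
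\end{proof}

Each known case of (1) yields an unconditional case of (2) through Corollary~\ref{critcor}. Statement (1) holds for $d\le4$ by \cite[Section 5]{At1}, so (2) holds for $n\le4$. It also holds for barycentric subdivisions of polyhedral subdivisions of a simplex \cite{JMS}. So (2) holds for the barycentric subdivision of every $W$-invariant polyhedral fan that refines the Coxeter fan.

\section{Remarks on Eulerian polynomials and other symmetries}\label{RemSec}

The Frobenius characteristic of $Q_{\sg_n}(t)$ is $Q_n(\x,t)$; see \cite[Section 5]{ShWa}. To obtain $\tilde Q_n(\x,t)$, let $W$ have type $B_n$ and take invariants in (\ref{coxchar}) under the group of sign changes. The subgroups $W_J$ are the products of a group of type $B_k$ with a Young subgroup of $\sg_{n-k}$. The invariant part of $\det(t-w)$ for the factor $B_k$ is $t^k$, since the exterior powers of $\R^k$ in positive degree have no invariants under sign changes. The resulting graded character of $\sg_n$ therefore has Frobenius characteristic
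$$\sum_{k=0}^nt^kh_k(\x)Q_{n-k}(\x,t),$$
where $h_k(\x)$ is the complete homogeneous symmetric function. This equals $\tilde Q_n(\x,t)$ by \cite[Proposition 3.3]{ShWa}. Thus Theorem~\ref{weylth} contains the Schur-$\gamma$-positivity of both polynomials.

There is also a $q$-analog in every type. Replace each irreducible character in $Q_W(t)$ by its fake degree, which is a polynomial in $q$ with nonnegative coefficients. By Theorem~\ref{coxth}, the result is a $q$-$\gamma$-positive $q$-analog of the Eulerian polynomial of $W$. For $W=\sg_n$ it is the polynomial $A_n(q,t)$ of \cite{ShWa}.

The group in Theorem~\ref{coxth} cannot be enlarged. Suppose that $G\le O(V)$ properly contains an essential reflection group $W$ and preserves its Coxeter fan. Then some element of $G$ stabilizes $C$ and permutes its rays nontrivially, so $G$ has fewer than $n$ orbits of rays. The trivial character therefore has negative multiplicity in $\Gamma_1=[A^1]-n\cdot1$.

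Nor can Theorem~\ref{arrth} be extended to reflections in hyperplanes outside $\mathcal A$. If $\mathcal A$ consists of the two coordinate axes in $\R^2$ and $W$ is generated by the reflection that exchanges them, then $\Gamma_1=\sgn-1$.

\end{document}
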